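\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{example}[theorem]{\indent\sc Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trdeg}{tr.deg}

\title{Rodrigues operators on abelian varieties and algebraic independence
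for values of hypergeometric functions with conjugate parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a lower bound for the transcendence degree of values of Gauss hypergeometric
functions whose rational parameters run through a set of Galois conjugates. It holds at
every nonzero point of the unit disc, algebraic or not, with no condition on the height.
For example, at every such algebraic point, five explicit hypergeometric equations each
supply one value so that the five numbers are algebraically independent. We also obtain
systems of $G$-functions with arbitrarily many independent values at every algebraic point
of a punctured disc. The proof uses Rodrigues-type operators on a vector extension of an
abelian variety.
\end{abstract}

\section{Introduction}

The subject of this article is the algebraic independence of values of the Gauss series
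$${}_2F_1(a,b,c\,|z)=\sum_{k=0}^{\infty}\frac{(a)_k(b)_k}{(c)_k\,k!}z^k$$
when the point is fixed and the rational parameters vary.

Kawashima \cite{Ka1} generalized the Rodrigues formula and deduced a linear independence
criterion for values of Gauss functions with varying parameters; he extended the method in
\cite{Ka2}. These criteria share two limitations with the general theory of $G$-functions
\cite{Bo,An1}. The point must be very close to $0$ in terms of its height, and at a given
point only relations of bounded degree are excluded. The Siegel--Shidlovskii theorem for
$E$-functions has neither limitation, and one would like to remove both for $G$-functions.

For linear relations among abelian integrals, the first limitation is removed by
W\"ustholz's analytic subgroup theorem (see \cite{HW}), which Wolfart \cite{Wo} applied to
Gauss functions. For algebraic relations, the model is Chudnovsky's theorem \cite{Ch},
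reproved by Andr\'e \cite{An2}: the values of ${}_2F_1(\frac12,\frac12,1\,|z)$ and its
derivative at an algebraic point of the punctured unit disc are algebraically independent.
Its extensions to abelian varieties by Vasil'ev \cite{Va}, Grinspan \cite{Gr} and Tosi
\cite{To} again give two independent numbers. We go beyond two, and we control the
parameters from which the independent values come.

Let $a,b,c\in\Q$ satisfy
\begin{equation}\label{irr}
a,\ b,\ c,\ c-a,\ c-b\notin\Z,
\end{equation}
and let $N$ be their least common denominator. For $t\in(\Z/N\Z)^{\times}$, represented by
any integer, put
$$F_t(z)={}_2F_1(ta,tb,tc\,|z).$$
We call $t$ \emph{hyperbolic} if
$$\langle ta\rangle+\langle -tb\rangle+\langle t(c-a)\rangle+\langle t(b-c)\rangle=2,$$
where $\langle x\rangle$ is the fractional part of $x$. Let $s$ be the number of hyperbolic
classes. By the interlacing criterion \cite{BH}, $s=0$ if and only if $F_1$ is an algebraic
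function.

\begin{theorem}\label{main}
Assume \eqref{irr} and $s>0$. Let $I$ be a nonempty subset of $(\Z/N\Z)^{\times}$ with
$I=-I$. Then for every complex number $\alpha$ with $0<|\alpha|<1$,
$$\trdeg_{\Q}\Q\bigl(\alpha,\ F_t(\alpha),\ F_t'(\alpha)\ :\ t\in I\bigr)\ \ge\ \frac{|I|}{s}.$$
\end{theorem}

For an explicit family, take a prime $p\ge7$. For $1\le k\le(p-1)/2$, let $S_k(\alpha)$ be
the set of values at $\alpha$ of the two functions
$${}_2F_1\Bigl(\frac1{12}-\frac{k}{2p},\,\frac1{12}+\frac{k}{2p},\,\frac23\,\Big|z\Bigr),\qquad
{}_2F_1\Bigl(-\frac1{12}+\frac{k}{2p},\,-\frac1{12}-\frac{k}{2p},\,-\frac23\,\Big|z\Bigr)$$
and of their first derivatives.

\begin{corollary}\label{cor}
Let $\alpha$ be algebraic with $0<|\alpha|<1$. The union of any $j$ of the sets
$S_k(\alpha)$ contains at least $j/\lfloor p/6\rfloor$ algebraically independent numbers.
For $p=7$ and $p=11$, one can choose one number from each $S_k(\alpha)$ so that the chosen
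numbers are algebraically independent.
\end{corollary}

Using all the sets, we obtain the following lower bounds.
$$
\begin{array}{|c|c|c|c|c|c|c|c|}
\hline
p&7&11&13&17&19&23&29\\
\hline
\text{independent values}\ \ge&3&5&3&4&3&4&4\\
\hline
\end{array}
$$
With other differential systems of rank two, the number becomes arbitrarily large.

\begin{theorem}\label{large}
For every $n\ge1$ there exist $\varepsilon>0$ and matrices
$Y_1,\ldots,Y_n\in\mathrm{GL}_2(\Qb[[z]])$, whose entries are $G$-functions, such that
$$\trdeg_{\Q}\Q\bigl(\alpha,\ \text{\rm entries of }Y_j(\alpha)\ :\ j\in J\bigr)\ge|J|$$
for all $J\subseteq\{1,\ldots,n\}$ and all complex $\alpha$ with $0<|\alpha|<\varepsilon$.
\end{theorem}

These results fall short of a full Siegel--Shidlovskii theorem. At a general point one
expects three independent numbers in each $S_k(\alpha)$, and we obtain at most one per set.
We give no measure of independence, and \eqref{irr} excludes the reducible case $b=1$
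treated in \cite{Ka1}.

For algebraic $\alpha$ our statements lie within the scope of Grothendieck's period
conjecture. Results on that conjecture have been announced in the OpenAI preprint
\emph{Monodromy and algebraic relations among periods}, which we know only through its use
as a hypothesis in \cite{Wa}; they may well imply this case. For transcendental $\alpha$
our statements belong to Andr\'e's generalization of the conjecture. Our proofs are
unconditional and do not use the announcement.

We describe the method. The values in question express, in de Rham coordinates, the graph
$\Lambda$ of parallel transport between two abelian varieties. The complex span $W$ of
$\Lambda$ in the Lie algebra of the product is not much larger than its real span, since
only hyperbolic classes contribute to the difference. Therefore few theta functions on $W$
can be distinguished at a given precision. On the other hand, Rodrigues-type operators
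produce many such functions without raising the level. Comparing the two counts gives the
bound. The operators are relatives of Hirota's bilinear derivatives \cite{Hi}. The use of
quasi-periodic functions goes back to Chudnovsky, and the zero estimate follows Philippon
\cite{Ph2}, with an intersection inequality as in Faltings \cite{Fa}.

In Section 2 we state a general theorem on abelian varieties (Theorem \ref{general}).
Section 3 introduces the operators and an associated matrix. We show in Section 4 that this
matrix is very close to one of small rank, and in Section 5 that it has full rank. Section
6 completes the proof of Theorem \ref{general} and gives examples, including Theorem
\ref{large}. Section 7 treats Gauss functions. The Appendix puts Philippon's criterion for
algebraic independence into the matrix form that we need.

\section{Vector extensions of abelian varieties}

Let $\cA$ be a complex abelian variety of dimension $g$. Put $H_{\Z}=H_1(\cA(\C),\Z)$ and
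$H=H_{\Z}\otimes\Q$, and let $\cF$ be the kernel of $H_{\C}\to\Lie\cA$. Then
$$H_{\C}=\cF\oplus\overline{\cF}=\cF\oplus H_{\R}.$$
The universal vector extension $\cA^{\natural}$ is an extension of $\cA$ by the vector
group $\cF$, and $\cA^{\natural}(\C)=H_{\C}/H_{\Z}$ (see \cite{MM}). A model of $\cA$ over
a field $k\subseteq\C$ gives a $k$-structure on $H_{\C}=\Lie\cA^{\natural}$, namely the de
Rham homology. The words ``defined over $k$'' refer to this structure.

Suppose that a CM field $K$ of degree $d$ acts on $\cA$ up to isogeny, with $\dim_KH=2r$,
so that $g=rd$. Let $\Lambda\subset H$ be a $K$-subspace of dimension $r$. For an embedding
$\sigma:K\to\C$, let $H_\sigma\subset H_{\C}$ and $\Lambda_\sigma\subset\Lambda_{\C}$ be
the $\sigma$-eigenspaces. We call $\sigma$ \emph{definite} if $H_\sigma\subseteq\cF$ or
$H_\sigma\subseteq\overline{\cF}$, and \emph{transversal} if
$\Lambda_\sigma\cap\cF=\Lambda_\sigma\cap\overline{\cF}=0$. These properties exclude each
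other, and both are stable under complex conjugation.

\begin{theorem}\label{general}
Assume that every embedding is definite or transversal, and that the set $\Sigma$ of
transversal embeddings is nonempty. Let $I$ be a nonempty set of embeddings, stable under
complex conjugation. Let $k\subseteq\C$ be an algebraically closed field over which $\cA$
and the $\Lambda_\sigma$ with $\sigma\in I$ are defined. Then
$\trdeg_{\Q}k\ge|I|/|\Sigma|$.
\end{theorem}

We keep these assumptions until the theorem is proved, and write $s=|\Sigma|$. Define
$$E=\bigoplus_{\sigma\in I}\Lambda_\sigma\ \oplus\bigoplus_{\sigma\in\Sigma\setminus I}H_\sigma\
\oplus\bigoplus_{\sigma\notin\Sigma\cup I}(H_\sigma\cap\cF).$$
The summands of the third kind come in conjugate pairs, one equal to $H_\sigma$ and the
other to $0$. Thus $E$ is stable under $K$, is defined over $k$, and also has a basis in
$H\otimes\Qb$. For $\sigma\in\Sigma$, the spaces $H_\sigma\cap\cF$ and
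$H_\sigma\cap\overline{\cF}$ both have dimension $r$, so
$H_\sigma=\Lambda_\sigma\oplus(H_\sigma\cap\cF)$. Inspecting each eigenspace, we find
\begin{equation}\label{incl}
\Lambda_{\C}\cap\cF\subseteq E\subseteq\Lambda_{\C}+(E\cap\cF),\qquad
H_\sigma\subseteq E+\cF\quad(\sigma\in\Sigma).
\end{equation}
Put
$$\lambda=\frac{|\Sigma\setminus I|}{d}\in[0,1),\qquad \fw=E/(E\cap\cF),\qquad
V=\cF/(E\cap\cF),$$
and let $m=\dim\fw$, $e=\dim V$. Counting dimensions gives
\begin{equation}\label{dims}
\dim E=(1+\lambda)g,\qquad m=rs+\frac r2|I\setminus\Sigma|,\qquad e=m-\lambda g>0,
\end{equation}
and hence
\begin{equation}\label{expo}
\frac{2m-\lambda g}{rs}=\frac{2s+|I\setminus\Sigma|-|\Sigma\setminus I|}{s}=1+\frac{|I|}{s}.
\end{equation}

\begin{lemma}\label{stable}
Let $\cF'\subset H_{\C}$ be a $K$-stable subspace of dimension $g$, sufficiently close to
$\cF$. Let $P\subseteq H$ be a $\Q$-subspace that is a Hodge substructure for $\cF'$, that
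is, $P_{\C}=(P_{\C}\cap\cF')\oplus(P_{\C}\cap\overline{\cF'})$. Then
$$\dim(E\cap P_{\C})\le\frac{1+\lambda}{2}\dim_{\Q}P.$$
\end{lemma}
\begin{proof}
For $\cF'$ close to $\cF$, the definite and the transversal embeddings are the same as for
$\cF$. Let $\delta(P)$ be the left side minus the right side. Hodge substructures are closed
under sums and intersections, and
$$\delta(P+P')+\delta(P\cap P')\ge\delta(P)+\delta(P').$$
So a sum of two substructures maximizing $\delta$ again maximizes $\delta$. Since
$\delta(xP)=\delta(P)$ for $x\in K^{\times}$, the maximum is attained at a $K$-subspace $P$.
Put $j=\dim_KP$.

Take $\sigma\in\Sigma$. The space $\Lambda_\sigma\cap P_\sigma$ meets both summands of
$P_\sigma=(P_\sigma\cap\cF')\oplus(P_\sigma\cap\overline{\cF'})$ trivially. Hence
$\dim_K(\Lambda\cap P)\le j/2$. It follows that
$$\dim(E\cap P_{\C})\le|I|\,\frac j2+|\Sigma\setminus I|\,j+\bigl(d-|\Sigma\cup I|\bigr)\frac j2
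=\frac{1+\lambda}{2}\,dj.\qedhere$$
\end{proof}

\section{Rodrigues operators}

Let $G=\cA^{\natural}/(E\cap\cF)$. It is an extension of $\cA$ by $V$, defined over $k$,
and $\fw\subseteq\Lie G$. Let $\varpi:G\to\cA$ be the projection. Fix a very ample line
bundle $\cL$ on $\cA$ over $k$. A local section of $\varpi^*\cL^L$ has \emph{degree} at
most $n$ if it is a polynomial of degree at most $n$ on the fibres of $\varpi$. Invariant
vector fields on $G$ commute with those tangent to $V$, so they do not raise the degree of a
function.

Cover $\cA$ by affine open sets $\mathcal U_a$ on which $\cL$ and the $V$-torsor $G$ are
trivial. Let $g_{ab}$ be the transition functions of $\cL$, so that a section of
$\varpi^*\cL^L$ is a family $(f_a)$ with $f_a=g_{ab}^Lf_b$. Let $v_1,\ldots,v_e$ be a basis
of $V^*$ over $k$. Choose functions $\phi_{i,a}$ of degree one on
$\varpi^{-1}(\mathcal U_a)$ with linear part $v_i$. The differences
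$\phi_{i,b}-\phi_{i,a}$ form a cocycle with values in $\cO_{\cA}$. Since $\cL$ is ample,
the map
$$\Lie\cA\longrightarrow H^1(\cA,\cO_{\cA}),\qquad u\longmapsto[\,u(\log g_{ab})\,]$$
is an isomorphism. After adding to the $\phi_{i,a}$ functions on $\mathcal U_a$, we may
therefore assume that
$$\phi_{i,b}-\phi_{i,a}=u_i(\log g_{ab})\quad\text{for some }u_i\in\Lie\cA.$$
Lift $u_i$ to $\tilde u_i\in\Lie G$. All these choices are made over $k$.

\begin{definition}
The \emph{Rodrigues operators} on $\varpi^*\cL^L$ are the products
$D^\mu=D_1^{\mu_1}\cdots D_e^{\mu_e}$, where
$$(D_if)_a=(\tilde u_i+L\phi_{i,a})f_a.$$
\end{definition}

The cocycle relation shows that $D_if$ is again a section of $\varpi^*\cL^L$. The operator
$D_i$ plays the role of $\partial_z+b(z)/a(z)$ in \cite{Ka1}. It raises the degree by one,
but it does not change the level $L$.

Choose sections $x_0,\ldots,x_g$ of $\cL$ over $k$, without common zero and with
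$x_0(0)\ne0$. They define a finite surjection $\cA\to\mathbb P^g$, so their monomials of a
given degree are linearly independent. For a large integer $T$, put
$L=\lfloor T^\lambda\rfloor$ and
$$f_{\mu,\nu}=D^\mu(x_0^{\nu_0}\cdots x_g^{\nu_g})\qquad(0\le\mu_i<T,\quad|\nu|=L).$$
By \eqref{dims}, the number of these sections is
$$R=T^e\binom{L+g}{g}\asymp T^m.$$
They have degree at most $eT$. The leading term of $f_{\mu,\nu}$ on the fibres is
$L^{|\mu|}v^\mu x^\nu$, so they are linearly independent. From now on, $C$ denotes various
positive constants. These and the implied constants do not depend on $T$.

Let $h$ be the positive Hermitian form of $\cL$ on $\Lie\cA$, pulled back to $H_{\C}$. By
the Appell--Humbert theorem, sections of $\varpi^*\cL^L$ are entire functions on $H_{\C}$,
invariant under $E\cap\cF$, with
\begin{equation}\label{theta}
f(w+\gamma)=\chi(\gamma)^L\exp\Bigl(\pi Lh(w,\gamma)+\frac{\pi L}2h(\gamma,\gamma)\Bigr)f(w)
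\qquad(\gamma\in H_{\Z}),
\end{equation}
where $|\chi(\gamma)|=1$.

\begin{lemma}\label{growth}
For $w\in H_{\C}$ we have
$|f_{\mu,\nu}(w)|\le\bigl(CT(1+|w|)\bigr)^{eT}\exp\bigl(CL(1+|w|^2)\bigr)$.
\end{lemma}
\begin{proof}
In this trivialization $D_i=\tilde u_i+L\phi_i$, where $\phi_i$ is entire, is affine along
$\cF$, and satisfies $\phi_i(w+\gamma)=\phi_i(w)-\pi h(u_i,\gamma)$. Since
$H_{\C}=\cF\oplus H_{\R}$ and $H_{\R}/H_{\Z}$ is compact, $|\phi_i(w)|\le C(1+|w|)$.
Similarly $|x_j(w)|\le\exp(C(1+|w|^2))$. Start with the unit ball around $w$, and shrink its
radius by $1/(eT)$ at each application of some $D_i$. By Cauchy's inequality, each step
multiplies the supremum by at most $CT(1+|w|)$.
\end{proof}

Let $\partial_1,\ldots,\partial_m$ be a basis of $\fw$ over $k$, and let $C_0$ be a
positive integer, to be fixed in Section 5. Consider the matrix with $R$ columns
\begin{equation}\label{matrix}
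\Bigl(\partial^\tau(f_{\mu,\nu}/x_0^L)(0)\Bigr)_{\tau,\,(\mu,\nu)},\qquad|\tau|\le(g+e)C_0T.
\end{equation}

Take an affine neighbourhood of $0$ in $G$ on which $x_0\neq0$. Choose generators $y_l$ of
its coordinate ring that include the $x_j/x_0$ and the functions $\phi_{i,a}$ for the
trivialization $x_0$. Write each $\partial_jy_l$ and $\tilde u_iy_l$ as a polynomial in the
generators. Let $\theta=(\theta_1,\ldots,\theta_q)\in k^q$ contain the coefficients of
these polynomials and the values $y_l(0)$. After enlarging $\theta$, we may assume that
$\mathcal S=\operatorname{Spec}\Q[\theta]$ is smooth, that $\cA$ with its $K$-action extends
to an abelian scheme over $\mathcal S$, that $E$ and $E\cap\cF$ extend to subbundles, and
that the algebraic data of this section extend with the same properties on every fibre.
None of this depends on $T$. For $\xi\in\mathcal S(\C)\subseteq\C^q$, a subscript $\xi$
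denotes the fibre at $\xi$.

\begin{lemma}\label{size}
There is a matrix $M_T$ with entries in $\Z[X_1,\ldots,X_q]$, of degree $O(T)$ and
logarithmic height $O(T\log T)$, such that $M_T(\xi)$ is the matrix \eqref{matrix} of the
fibre at $\xi$, for every $\xi\in\mathcal S(\C)$.
\end{lemma}
\begin{proof}
We start with a monomial of degree $L\le T$ in the $y_l$ and apply $O(T)$ operators $D_i$ or
$\partial_j$. Each raises the total degree in $\theta$ and the $y_l$ by $O(1)$, and
multiplies the sum of the absolute values of the coefficients by $O(T)$. Finally we
substitute the $y_l(0)$.
\end{proof}

\section{Pad\'e-type approximation along $\Lambda$}

Fix $\kappa$ with $1<\kappa<1+|I|/s$, and put $U=T^\kappa$.

\begin{proposition}\label{small}
As $T\to\infty$, we can write $M_T(\theta)=M'+M''$, where $M'$ has rank $o(R)$ and the
entries of $M''$ have absolute value at most $\exp(-U)$.
\end{proposition}
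\begin{proof}
Let $W=\Lambda_{\C}/(\Lambda_{\C}\cap\cF)\subseteq\Lie\cA$, with the norm given by $h$.
Since $\dim(\Lambda_{\C}\cap\cF)=r(d-s)/2$, the real dimension of $W$ is $g+rs$. It contains
$\Lambda_{\R}$, of dimension $g$, in which $\Gamma=\Lambda\cap H_{\Z}$ is a lattice. Let
$y(w)$ be the distance from $w\in W$ to $\Lambda_{\R}$.

For $\boldsymbol p\in\C^R$ of Euclidean norm at most $1$, put
$f=\sum p_{\mu,\nu}f_{\mu,\nu}$. By \eqref{incl}, the restriction of $f$ to $\Lambda_{\C}$
descends to $W$. For a constant $C_1>0$, define
$$Q(w)=\frac\pi2h(w,w)+C_1y(w)^2,\qquad\psi(w)=|f(w)|\exp(-LQ(w)).$$
By \eqref{theta}, $\psi$ is $\Gamma$-periodic. Modulo $\Gamma$ we may assume
$|w|\le C+y(w)$. So Lemma \ref{growth} gives, for $C_1$ large enough,
$$\psi(w)\le\exp(CT\log T)\,(1+y(w))^{eT}\exp(-Ly(w)^2).$$
Therefore $\psi$ attains its maximum. With $Y=2\sqrt{U/L}$ and $T$ large, we also have
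\begin{equation}\label{far}
\psi(w)\le\exp(-3U)\quad\text{if }y(w)\ge Y.
\end{equation}

Choose a finite set $\mathcal P\subset W$ such that every $w$ with $y(w)\le Y$ lies within
$L^{-1/2}$ of $\mathcal P+\Gamma$. We can do this with
$$|\mathcal P|\ll L^{(g+rs)/2}Y^{rs}\ll T^{(\lambda g+\kappa rs)/2}=o(R),$$
where the last step uses \eqref{expo}. Let $n_0$ be a constant, chosen below. Let
$\mathcal N\subseteq\C^R$ be the subspace of vectors for which $f|_W$ vanishes to order at
least $n_0$ at each point of $\mathcal P$, and hence of $\mathcal P+\Gamma$. Its codimension
is $o(R)$.

We claim that $\psi\le\exp(-3U)$ on all of $W$ if $\boldsymbol p\in\mathcal N$. Otherwise,
by \eqref{far}, the maximum is positive and is attained at a point $w_0$ within $L^{-1/2}$
of some $w_1\in\mathcal P+\Gamma$. As $Q$ is a real quadratic form,
$$Q(w_1+\zeta)=Q(w_1)+\operatorname{Re}\ell(\zeta)+Q(\zeta)$$
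for a complex linear form $\ell$. The holomorphic function
$$\Phi(\zeta)=f(w_1+\zeta)\exp\bigl(-LQ(w_1)-L\ell(\zeta)\bigr)$$
satisfies $|\Phi(\zeta)|=\psi(w_1+\zeta)\exp(LQ(\zeta))$. Hence $|\Phi|\le C_2\psi(w_0)$ on
the ball $|\zeta|\le2L^{-1/2}$, where $C_2$ depends only on $Q$. The Schwarz lemma gives
$$\psi(w_0)\le|\Phi(w_0-w_1)|\le2^{-n_0}C_2\,\psi(w_0).$$
This is impossible once $2^{n_0}>C_2$, and the claim follows.

Thus, for $\boldsymbol p\in\mathcal N$, we have $|f/x_0^L|\le\exp(-3U+CL)$ on a fixed ball
around $0$ in $\Lambda_{\C}$. By \eqref{incl}, each $\partial_j$ is represented by a vector
of $\Lambda_{\C}$. Cauchy's inequality now bounds the coordinates of
$M_T(\theta)\boldsymbol p$ by $\exp(-3U+CT\log T)\le\exp(-U)$. Take for $M''$ the product
of $M_T(\theta)$ with the orthogonal projection onto $\mathcal N$.
\end{proof}

\section{Nonvanishing of determinants}

We need a zero estimate in which the degree $n$ may be much larger than the level $L$. We
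give the proof, which adapts that of \cite{Ph2}. In the next lemma, $G$ is any extension of
a complex abelian variety $\cA$ of dimension $g$ by a vector group $V$ of dimension
$e\ge1$, and $\fw$ is any subspace of $\Lie G$. Degrees of abelian subvarieties refer to
the very ample bundle $\cL$.

\begin{lemma}\label{zero}
Let $L,n,S$ be positive integers. Let $f\ne0$ be a section of $\varpi^*\cL^L$ of degree at
most $n$, all of whose derivatives along $\fw$ of order at most $(g+e)S$ vanish at $0$.
Then there is a connected algebraic subgroup $G'\ne G$ such that
$$\binom{S+\rho}{\rho}\deg B\le\binom{g+e}{e}(\deg\cA)\,(3L)^{g-g'}n^{e-e'},$$
where $B=\varpi(G')$, $g'=\dim B$, $e'=\dim(G'\cap V)$ and
$\rho=\dim\fw/(\fw\cap\Lie G')$.
\end{lemma}
\begin{proof}
\emph{Step 1: the subgroup.} Let $X_i\subset G$ be the algebraic set on which the
derivatives of $f$ along $\fw$ of order at most $iS$ vanish. Then
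$G\ne X_0\supseteq\cdots\supseteq X_{g+e}\ni0$. So $\dim X_i=\dim X_{i+1}$ for some
$i<g+e$. Let $Z$ be a component of $X_{i+1}$ of this dimension, and let $G'\neq G$ be the
identity component of its stabilizer.

Let $\cJ$ be the ideal sheaf generated, in local trivializations, by the functions
$x\mapsto\partial^\tau f(x+z)$ with $z\in Z$ and $|\tau|\le iS$. Its zero set is
$\{x:x+Z\subseteq X_i\}$. For such $x$, the set $x+Z$ is a component of $X_i$. Hence the
zero set is a finite union of cosets of $G'$, and $G'$ is one of its components.

Since $G'+Z\subseteq X_{i+1}$, all derivatives along $\fw$ of order at most $S$ of elements
of $\cJ$ vanish on $G'$. Choose $\rho$ vectors of $\fw$ that are independent modulo
$\Lie G'$. Near any point of $G'$ there are exponential coordinates $(t,t',t'')$ in which
these vectors are the $\partial/\partial t_j$ and $G'=\{t=t'=0\}$. Then
$\cJ\subseteq(t)^{S+1}+(t')$. So the length $\ell$ of $\cO_G/\cJ$ at the generic point of
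$G'$ satisfies
\begin{equation}\label{length}
\ell\ge\binom{S+\rho}{\rho}.
\end{equation}

\emph{Step 2: global generators.} The functions of degree at most one form a vector bundle
$\mathcal E$ on $\cA$, which is an extension of $V^*\otimes\cO$ by $\cO$. The projective
bundle $\overline G=\operatorname{Proj}\operatorname{Sym}\mathcal E$ compactifies $G$. Since
$\mathcal E$ is an extension of trivial bundles, $\cO(1)$ is nef and its $(e+1)$st power is
numerically zero. Put $\cM=\varpi^*\cL^{3L}\otimes\cO(n)$. Its global sections are the
sections of level $3L$ and degree at most $n$.

View sections as entire functions on $\Lie G$. For a section $\vartheta$ of $\cL$ and
$u,u'\in\Lie G$, the function
$$x\longmapsto f(x+u)\,\vartheta(x-u+u')^L\,\vartheta(x-u')^L$$
satisfies \eqref{theta} with level $3L$, because the three shifts add up to zero. It is thus
a section of $\cM$, algebraic by GAGA. The same holds for its derivatives with respect to
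$u$. Take those of order at most $iS$ along $\fw$, at points $u$ above $Z$. They belong to
$\cJ$. Given $x$ and $u$, we can choose $\vartheta$ and $u'$ so that the last two factors do
not vanish. By the Leibniz rule, these sections of $\cM$ therefore generate $\cJ$ on $G$.

\emph{Step 3: intersection.} Take $g+e-\dim G'$ general linear combinations of these
sections. They form a regular sequence in the local ring of $G$ at the generic point of
$G'$. Intersect their divisors one at a time, discarding at each step the components that do
not contain $G'$. As $\cM$ is nef, discarding components does not increase the
$\cM$-degree. We end with the closure $\overline{G'}$, with multiplicity at least $\ell$.
Hence
$$\ell\cdot(\cM^{g'+e'}\cdot\overline{G'})\le\cM^{g+e}=\binom{g+e}{e}(3L)^gn^e\deg\cA.$$
The fibres of $\overline{G'}\to B$ are linear spaces of dimension $e'$. By nefness,
$\cM^{g'+e'}\cdot\overline{G'}\ge(3L)^{g'}n^{e'}\deg B$. With \eqref{length}, this proves
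the lemma.
\end{proof}

\begin{proposition}\label{rank}
If $C_0$ is large enough, then for all large $T$ the matrix $M_T(\xi)$ has rank $R$ at
every $\xi\in\mathcal S(\C)$ with $|\xi-\theta|\le\exp(-U)$.
\end{proposition}
\begin{proof}
Near $\theta$, identify $H_1(\cA_\xi(\C),\Z)$ with $H_{\Z}$. Then $\cF_\xi$ and $E_\xi$ are
$K$-stable subspaces of $H_{\C}$ that vary holomorphically with $\xi$.

Suppose that the rank is less than $R$. The $f_{\mu,\nu}$ are linearly independent on
$G_\xi$, so Lemma \ref{zero} applies with $S=C_0T$ and $n=eT$. It gives $G'\ne G_\xi$ with
\begin{equation}\label{obstr}
(C_0T)^\rho\deg B\le C_3T^{\lambda(g-g')+e-e'},
\end{equation}
where $C_3$ is independent of $C_0$, $T$ and $\xi$. Put $P=H_1(B(\C),\Q)\subseteq H$.

We first show that
\begin{equation}\label{fake}
\dim(E_\xi\cap P_{\C})\le\dim(E\cap P_{\C})\le(1+\lambda)g'.
\end{equation}
The second inequality is Lemma \ref{stable} for $\cF'=\cF_\xi$. For the first, note that
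$H_1(B(\C),\Z)$ has covolume $(\deg B)/g'!$ for the Riemann form of $\cL_\xi$. This form is
uniformly comparable to a fixed Euclidean form on $H_{\R}$. By \eqref{obstr} and
Minkowski's second theorem, $P$ has a basis of vectors of $H_{\Z}$ of norm at most $T^C$.
Form a matrix from this basis and a fixed basis of $E$ in $H\otimes\Qb$. By Liouville's
inequality, each nonzero minor has absolute value at least $T^{-C}$. Replacing the basis of
$E$ by a nearby basis of $E_\xi$ changes the minors by at most $T^C\exp(-U)$. So the rank of
this matrix does not drop, which proves \eqref{fake}.

Let $\fh\subseteq H_{\C}$ be the Lie algebra of the inverse image of $G'$ in
$\cA_\xi^{\natural}$. That group is an extension of $B$ by a vector group of dimension
$g-e+e'$. Its period lattice is therefore $H_1(B(\C),\Z)$. Consequently
$P_{\C}\subseteq\fh\subseteq P_{\C}+\cF_\xi$ and $\dim\fh/P_{\C}=g-g'-e+e'$. From
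\eqref{dims} and \eqref{fake} we obtain
\begin{equation}\label{rho}
\begin{aligned}
\rho=\dim E_\xi-\dim(E_\xi\cap\fh)
&\ge(1+\lambda)(g-g')-(g-g'-e+e')\\
&=\lambda(g-g')+e-e'.
\end{aligned}
\end{equation}
So \eqref{obstr} gives $C_0^\rho\le C_3$. Choose $C_0>C_3$. Then $\rho=0$, that is,
$E_\xi\subseteq\fh$.

For $\sigma\in\Sigma$, the last inclusion in \eqref{incl} persists near $\theta$. Hence
$H_\sigma\subseteq P_{\C}+\cF_\xi$. As $P$ is a Hodge substructure, it follows that
$H_\sigma\cap\overline{\cF_\xi}\subseteq P_{\C}$. Applying this to $\bar\sigma$ and
conjugating, we get $H_\sigma\subseteq P_{\C}$. The group $\operatorname{Aut}(\C)$ preserves
$P_{\C}$ and permutes the eigenspaces transitively, so $P=H$ and $g'=g$. Now \eqref{rho}
gives $e'=e$. Thus $G'=G_\xi$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{general} and examples}

\begin{proof}[Proof of Theorem \ref{general}]
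Lemma \ref{size} and Propositions \ref{small} and \ref{rank} verify the assumptions of Lemma
\ref{criterion} in the Appendix. Hence
$\trdeg_{\Q}k\ge\trdeg_{\Q}\Q(\theta)\ge\kappa-1$. Let $\kappa$ tend to $1+|I|/s$.
\end{proof}

We apply the theorem to the Gauss--Manin connection. Let $X$ be a smooth connected curve
over $\Qb$, and let $A\to X$ be an abelian scheme on which $K$ acts up to isogeny. Take
$x_0\in X(\Qb)$, $x\in X(\C)$ and a path from $x_0$ to $x$. Let $Y_\sigma(x)$ be the matrix
of parallel transport on the $\sigma$-eigenspace of de Rham homology, in a frame defined
over $\Qb$ and regular at both points. Let $\Sigma$ be the set of $\sigma$ whose eigenspace
contains both Hodge types.

\begin{corollary}\label{transport}
Assume that $\Sigma\neq\emptyset$, and that for each $\sigma\in\Sigma$ the $\sigma$-parts of
$\cF$ at $x_0$ and at $x$ have zero intersection after transport. Then for every nonempty
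set $I$ of embeddings that is stable under conjugation,
$$\trdeg_{\Q}\Qb\bigl(x,\ \text{\rm entries of }Y_\sigma(x):\sigma\in I\bigr)\ge|I|/|\Sigma|.$$
\end{corollary}
\begin{proof}
Take $\cA=A_{x_0}\times A_x$, and let $\Lambda$ be the graph of transport on rational
homology. Embeddings outside $\Sigma$ are definite. For $\sigma\in\Sigma$, the assumption
says that $\Lambda_\sigma\cap\cF=0$. The assumption for $\bar\sigma$ gives
$\Lambda_\sigma\cap\overline{\cF}=0$. In de Rham coordinates $\Lambda_\sigma$ is the graph
of $Y_\sigma(x)$, so Theorem \ref{general} applies.
\end{proof}

\begin{example}[Proof of Theorem \ref{large}]
Let $K$ be a CM field of degree $2n$, with embeddings
$\sigma_1,\bar\sigma_1,\ldots,\sigma_n,\bar\sigma_n$. Take a Hermitian form on $K^2$ that
has signature $(1,1)$ at $\sigma_1$ and is positive definite at
$\sigma_2,\ldots,\sigma_n$. With a sufficiently fine level structure, Shimura's construction
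\cite{Sh} gives a curve $X$ over $\Qb$, uniformized by the disc of negative lines in
$K^2\otimes_{K,\sigma_1}\C$, and an abelian scheme over $X$ with homology $K^2$. Here
$\Sigma=\{\sigma_1,\bar\sigma_1\}$. The Hodge lines at these two embeddings are the negative
line and the conjugate of its orthogonal complement. Each of them determines the point of
the disc. So Corollary \ref{transport} applies to every $x\ne x_0$ near a given
$x_0\in X(\Qb)$.

Let $z\in\Qb(X)$ be a local parameter at $x_0$, and expand $Y_j=Y_{\sigma_j}$ in powers of
$z$. Its entries are $G$-functions by \cite[Chapter V]{An1}. The polarization gives a
horizontal duality over $\Qb$ between the eigenspaces of $\sigma_j$ and $\bar\sigma_j$.
Hence $Y_{\bar\sigma_j}(x)$ is defined over the field generated over $\Qb$ by $x$ and the
entries of $Y_{\sigma_j}(x)$. Take $I=\{\sigma_j,\bar\sigma_j:j\in J\}$. Since $x$ is
algebraic over $\Q(z(x))$, Theorem \ref{large} follows.
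\end{example}

\section{Proof of Theorem \ref{main}}

\subsection{The hypergeometric family}

By \eqref{irr} we have $N\ge3$, so $K=\Q(\zeta_N)$ is a CM field. Consider the smooth
projective curve
$$y^N=x^{Nb}(1-x)^{N(c-b)}(1-zx)^{-Na}\qquad(z\ne0,1).$$
Let $A_z$ be the part of its Jacobian on which $y\mapsto\zeta_Ny$ acts by primitive $N$th
roots of unity. We recall the classical description of this family (see \cite{Wo,Ar}). It is
an abelian scheme over $\mathbb P^1\setminus\{0,1,\infty\}$, defined over $\Qb$, with an
action of $K$. The eigenspaces of its first cohomology are indexed by
$t\in(\Z/N\Z)^{\times}$ and have rank two. The $t$th one contains the class of
$$\eta_t=\frac{y^t\,dx}{x(1-x)}=x^{tb-1}(1-x)^{t(c-b)-1}(1-zx)^{-ta}\,dx.$$
By Euler's integral formula, the periods of $\eta_t$ span the solutions of the hypergeometric
equation with parameters $(ta,tb,tc)$. This equation is irreducible by \eqref{irr}, and
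$\eta_t$ and its Gauss--Manin derivative form a basis of the eigenspace over $\Qb(z)$. A
basis of solutions is given by $F_t$ and
\begin{equation}\label{second}
\widetilde F_t(z)=z^{1-tc}(1-z)^{t(c-a-b)}\,{}_2F_1(1-ta,1-tb,2-tc\,|z).
\end{equation}

On this eigenspace, the local monodromy at $0$ has two distinct eigenvalues, both $N$th
roots of unity. It becomes trivial after the substitution $z=w^N$. By the criterion of
N\'eron, Ogg and Shafarevich, the family then extends to an abelian scheme over
$X=\{w:w^N\ne1\}$. We apply Corollary \ref{transport} to the segment from $0$ to a point
$w_0$ with $w_0^N=\alpha$. We may work with cohomology instead of its dual, since all our
index sets are symmetric.

\subsection{Position of the Hodge lines}

\begin{lemma}\label{hodge}
The $t$th eigenspace contains both Hodge types if and only if $t$ is hyperbolic. In that
case, its Hodge lines at $0$ and at $w_0$ are distinct after transport.
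\end{lemma}
\begin{proof}
Put $\mu_0=\langle-tb\rangle$, $\mu_1=\langle t(b-c)\rangle$, $\mu_2=\langle ta\rangle$ and
$\mu_3=\langle t(c-a)\rangle$. These numbers lie in $(0,1)$, and their sum $\mu$ is an
integer. The holomorphic forms in the eigenspace are the $P(x)\omega$, where
$$\omega=x^{-\mu_0}(1-x)^{-\mu_1}(1-zx)^{-\mu_2}\,dx$$
and $P$ is a polynomial of degree at most $\mu-2$. Their space has dimension $\mu-1$. This
proves the first assertion.

Let $\mu=2$. The periods of $\omega$ span the same space as the two functions
$$\int_0^1x^{-\mu_0}(1-x)^{-\mu_1}(1-zx)^{-\mu_2}dx,\qquad
z^{\mu_0+\mu_1-1}\int_0^1x^{-\mu_3}(1-x)^{-\mu_2}(1-zx)^{-\mu_1}dx.$$
They are eigenfunctions of the local monodromy at $0$, with distinct eigenvalues. Hence they
are the periods of $\omega$ along two complex cycles $\gamma_1,\gamma_2$ that form an
eigenbasis for this monodromy. For $|z|<1$ both integrands have positive real part. So the
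Hodge line at $w_0$ annihilates neither $\gamma_1$ nor $\gamma_2$.

In a horizontal trivialization over $|w|<1$, the Hodge lines at $w$ and $\zeta_Nw$ differ by
the local monodromy. By continuity, the Hodge line at $0$ is an eigenline of that monodromy.
It therefore annihilates $\gamma_1$ or $\gamma_2$, and the two lines are distinct.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k$ be the algebraic closure in $\C$ of the field in the theorem. By Corollary
\ref{transport} and Lemma \ref{hodge}, it suffices to show that $Y_t(w_0)$ has entries in
$k$ for $t\in I$.

Let $\gamma$ be a horizontal section of de Rham homology whose value at $w=0$ is defined
over $\Qb$. Its coordinates in an algebraic frame lie in $\Qb[[w]]$. Thus
$\langle\eta_t,\gamma\rangle$ is a solution of the hypergeometric equation that lies in
$\Qb((w))$. It is therefore a $\Qb$-linear combination of $F_t(w^N)$ and
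$\widetilde F_t(w^N)$. It follows that the entries of $Y_t(w)$ are $\Qb(w)$-linear
combinations of these two functions and their derivatives.

By Gauss's contiguity relations and irreducibility, the last factor in \eqref{second} is a
$\Q(z)$-linear combination of $F_{-t}$ and $F'_{-t}$. The differential equations show that
all Taylor coefficients of $F_t$ and $F_{-t}$ at $\alpha$ lie in $k$. So the expansion of
$Y_t(w)$ at $w_0$ has coefficients in $k$, even if some of the rational functions above have
a pole there. In particular, $Y_t(w_0)$ has entries in $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $a_k=\frac1{12}-\frac k{2p}$, $b_k=\frac1{12}+\frac k{2p}$ and $c=\frac23$. We apply
Theorem \ref{main} to $(a_1,b_1,c)$, for which $N=12p$. Let $I_k$ be the set of
$t\in(\Z/N\Z)^{\times}$ with $t\equiv\pm k\pmod p$. It has eight elements. For $t\in I_k$,
the triple $(ta_1,tb_1,tc)$ is congruent modulo $\Z^3$, up to exchanging its first two
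entries, to
$$\pm(a_k,b_k,c)\qquad\text{or}\qquad\pm(c-a_k,c-b_k,c).$$
By contiguity and Euler's transformation, $F_t(\alpha)$ and $F_t'(\alpha)$ are algebraic
over $\Q(S_k(\alpha))$. These changes of parameters preserve hyperbolicity. Moreover
$$\langle a_k\rangle+\langle-b_k\rangle+\langle c-a_k\rangle+\langle b_k-c\rangle
=2+\langle a_k\rangle-a_k,$$
which equals $2$ exactly when $k<p/6$. Hence $s=8\lfloor p/6\rfloor$. Taking for $I$ a union
of $j$ sets $I_k$ gives the first assertion.

For $p=7$ and $p=11$, the union of any $j$ sets $S_k(\alpha)$ thus has transcendence degree
at least $j$. By Rado's theorem \cite{Ra}, this is exactly the condition for the family to
have an independent transversal.
\end{proof}

\section{Appendix}

The \emph{size} of a polynomial over $\Z$ is the maximum of its total degree and its
logarithmic height. Fix $\theta\in\C^q$ and $\kappa>1$, and put $U=T^\kappa$. We use the
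following special case of Philippon's criterion \cite[Th\'eor\`eme 2.11]{Ph1}.

\begin{lemma}\label{philippon}
Suppose that for every large integer $T$ there is a finite family of polynomials in
$\Z[X_1,\ldots,X_q]$ of size $O(T\log T)$, of absolute value at most $\exp(-U/2)$ at
$\theta$, and without common zero in the ball $|\xi-\theta|\le\exp(-U)$. Then
$\trdeg_{\Q}\Q(\theta)\ge\kappa-1$.
\end{lemma}

\begin{lemma}\label{criterion}
Let $\mathcal S=\operatorname{Spec}\Q[\theta]$. Suppose that for every large $T$ there is a
matrix $M$ over $\Z[X_1,\ldots,X_q]$, with $R=T^{O(1)}$ columns and with entries of size
$O(T\log T)$, such that:

$(i)$ $M(\xi)$ has rank $R$ for all $\xi\in\mathcal S(\C)$ with $|\xi-\theta|\le\exp(-U)$;

$(ii)$ $M(\theta)=M'+M''$, where $M'$ has rank $o(R)$ and the entries of $M''$ have absolute
value at most $\exp(-U)$.

\noindent Then $\trdeg_{\Q}\Q(\theta)\ge\kappa-1$.
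\end{lemma}
\begin{proof}
Among the minors of $M'$ of order $\operatorname{rank}M'$, take one of largest absolute
value, and let $J$ be its set of rows. By Cramer's rule, every row of $M'$ is a combination
of the rows in $J$ with coefficients of absolute value at most $1$. Write $M_J$ for the
submatrix of $M$ with these rows. In the maximum norm,
\begin{equation}\label{rows}
|M(\theta)\boldsymbol p|\le R\,|M_J(\theta)\boldsymbol p|+2R^2\exp(-U)\,|\boldsymbol p|
\qquad(\boldsymbol p\in\C^R).
\end{equation}

Number the coordinates so that $x=(\theta_1,\ldots,\theta_t)$ is a transcendence basis.
Choose a basis $\omega_1=1,\omega_2,\ldots,\omega_D$ of $\Q(\theta)$ over $\Q(x)$ inside
$\Z[\theta]$. Choose $0\ne\Delta\in\Z[x]$ with
$\Delta\theta_i\omega_j\in\sum_l\Z[x]\omega_l$ for all $i,j$. If $n$ is the largest degree
of an entry of $M$, then
\begin{equation}\label{expand}
\Delta(x)^nM(\theta)=\sum_{l=1}^DM^{(l)}(x)\,\omega_l,
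\end{equation}
where the $M^{(l)}$ have entries in $\Z[x]$ of size at most some integer $n'=O(T\log T)$.
This is an identity in $\Z[\theta]$, so it holds at every point of $\mathcal S(\C)$.

We look for $\boldsymbol p\in\Z[x]^R$, with partial degrees at most $n'$, such that
$M_J^{(l)}\boldsymbol p=0$ for all $l$. There are $R(n'+1)^t$ unknowns and at most
$D|J|(2n'+1)^t$ equations. Since $|J|=o(R)$, Siegel's lemma gives a nonzero solution of size
$O(T\log T)$.

We now use a device of Chudnovsky. Let $\xi\in\mathcal S(\C)$ lie in the ball, and let
$\xi'=(\xi_1,\ldots,\xi_t)$. Choose a multi-index $\beta$ of least length such that
$\boldsymbol p_\beta=\partial^\beta\boldsymbol p/\beta!$ does not vanish at $\xi'$. The
Leibniz rule gives $M_J^{(l)}(\xi')\boldsymbol p_\beta(\xi')=0$ for all $l$. For large $T$
we have $\Delta(\xi')\ne0$, so $M_J(\xi)\boldsymbol p_\beta(\xi')=0$ by \eqref{expand}.

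The coordinates of $M\boldsymbol p_\beta$ are integer polynomials of size $O(T\log T)$.
Those indexed by $J$ vanish at $\xi$, so they are at most $\exp(-U+O(T\log T))$ in absolute
value at $\theta$. By \eqref{rows}, all coordinates are at most $\exp(-U/2)$ in absolute
value at $\theta$. By $(i)$, one of them does not vanish at $\xi$.

Only finitely many $\beta$ occur as $\xi$ varies. Collect the resulting polynomials, and add
fixed integral generators of the ideal of $\mathcal S$. This family satisfies the
assumptions of Lemma \ref{philippon}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An1} Y.~Andr\'e, \emph{$G$-functions and Geometry}, Aspects of Mathematics E13,
Vieweg, 1989.

\bibitem{An2} Y.~Andr\'e, $G$-fonctions et transcendance, \emph{J. reine angew. Math.}
\textbf{476} (1996), 95--125.

\bibitem{Ar} N.~Archinard, Hypergeometric abelian varieties, \emph{Canad. J. Math.}
\textbf{55} (2003), 897--932.

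\bibitem{BH} F.~Beukers and G.~Heckman, Monodromy for the hypergeometric function
${}_nF_{n-1}$, \emph{Invent. Math.} \textbf{95} (1989), 325--354.

\bibitem{Bo} E.~Bombieri, On $G$-functions, in \emph{Recent Progress in Analytic Number
Theory}, Vol.~2, Academic Press, 1981, 1--67.

\bibitem{Ch} G.~V.~Chudnovsky, \emph{Contributions to the Theory of Transcendental Numbers},
Math. Surveys Monogr. 19, Amer. Math. Soc., 1984.

\bibitem{Fa} G.~Faltings, Diophantine approximation on abelian varieties, \emph{Ann. of
Math.} \textbf{133} (1991), 549--576.

\bibitem{Gr} P.~Grinspan, Measures of simultaneous approximation for quasi-periods of
abelian varieties, \emph{J. Number Theory} \textbf{94} (2002), 136--176.

\bibitem{Hi} R.~Hirota, \emph{The Direct Method in Soliton Theory}, Cambridge Univ. Press,
2004.

\bibitem{HW} A.~Huber and G.~W\"ustholz, \emph{Transcendence and Linear Relations of
$1$-Periods}, Cambridge Univ. Press, 2022.

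\bibitem{Ka1} M.~Kawashima, Rodrigues formula and linear independence for values of
hypergeometric functions with parameters vary, arXiv preprint, May 2023.

\bibitem{Ka2} M.~Kawashima, Linear independence of periods related to polylogarithms,
arXiv:2605.17756.

\bibitem{MM} B.~Mazur and W.~Messing, \emph{Universal Extensions and One Dimensional
Crystalline Cohomology}, Lecture Notes in Math. 370, Springer, 1974.

\bibitem{Ph1} P.~Philippon, Crit\`eres pour l'ind\'ependance alg\'ebrique, \emph{Publ. Math.
IH\'ES} \textbf{64} (1986), 5--52.

\bibitem{Ph2} P.~Philippon, Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs,
\emph{Bull. Soc. Math. France} \textbf{114} (1986), 355--383.

\bibitem{Ra} R.~Rado, A theorem on independence relations, \emph{Quart. J. Math.}
\textbf{13} (1942), 83--89.

\bibitem{Sh} G.~Shimura, Moduli and fibre systems of abelian varieties, \emph{Ann. of Math.}
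\textbf{83} (1966), 294--338.

\bibitem{To} R.~Tosi, On the algebraic independence of periods of abelian varieties and
their exponentials, arXiv:2309.02800.

\bibitem{Va} K.~G.~Vasil'ev, On the algebraic independence of the periods of abelian
integrals, \emph{Mat. Zametki} \textbf{60} (1996), 681--691.

\bibitem{Wa} Z.~Wang, Conditional proof of the full-denominator Lang--Rohrlich conjecture
via a Fermat period matrix, arXiv:2612.21122.

\bibitem{Wo} J.~Wolfart, Werte hypergeometrischer Funktionen, \emph{Invent. Math.}
\textbf{92} (1988), 187--216.

\end{thebibliography}
\end{document}
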